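\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{The minimum diameter of planar integral point sets:\\
order of magnitude and extremal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F(N)$ be the largest size of a non-collinear planar set whose distances
are integers not exceeding $N$, and let $T(x)$ be the largest number of
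divisors of a positive integer not exceeding $x$. We prove that
\[
 F(N)\asymp T(N^2)\sqrt{\frac{\log\log N}{\log N}}.
\]
This makes the Anning--Erd\H{o}s theorem quantitative up to a constant factor,
and it determines the minimum diameter $d(2,n)$ of an $n$-point planar
integral point set up to a power of $\log n$. In particular,
$d(2,n)=n^{(1/\log4+o(1))\log\log n}$. We also prove, for all large $n$, the
conjecture of Kurz and Wassermann that every set attaining $d(2,n)$ has $n-1$
points on a line. Both problems were left open by Greenfeld, Iliopoulou and
Peluse, whose structure theorem we use. The main step shows that a second
point off the line is impossible, by a determinant argument at the primes
where an associated curve of genus one breaks into four lines.
\end{abstract}

\medskip
\noindent\textit{2020 Mathematics Subject Classification.}
Primary 52C10; Secondary 11D45, 11N56.

\smallskip
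\noindent\textit{Keywords.}
Integral point sets, minimum diameter, Anning--Erd\H{o}s theorem, highly
composite numbers, determinant method.

\section{Introduction}

A finite subset of the plane is an \emph{integral point set} if it lies on no
line and the distance between any two of its points is an integer. Anning and
Erd\H{o}s showed that such sets can be arbitrarily large, although no infinite
non-collinear set has integral distances \cite{AE}. Infinite non-collinear
sets with rational distances do exist: on circles, and, by recent work of Qiu,
in affine general position in every dimension \cite{Qiu}. Their finite subsets
become integral after a dilation, but the diameter must then grow with the
number of points. The classical minimum-diameter problem asks how fast it must
grow; see \cite{HKM} and \cite[Section~5.11, Problem~8]{BMP}. We answer this
question in the plane.

Erd\H{o}s's argument with hyperbolas shows that an integral point set of
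diameter $N$ has $O(N^2)$ points \cite{Erdos}, and Solymosi improved this to
$O(N)$ \cite{Solymosi}. Harborth, Kemnitz and M\"oller constructed concyclic
examples with $N^{c/\log\log N}$ points \cite{HKM}. Kurz and Wassermann proved
an upper bound of this shape for sets with many collinear points
\cite[Theorem~4]{KW}. Greenfeld, Iliopoulou and Peluse then obtained the bound
$N^{O(1/\log\log N)}$ for all integral point sets \cite{GIP}. They recorded
two remaining problems \cite[Section~1.2]{GIP}: to find the exact asymptotics
of the minimum diameter, and to prove a conjecture of Kurz and Wassermann on
the shape of the extremal sets.

\begin{definition}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item $F(N)$ is the largest cardinality of an integral point set of diameter
at most $N$, and $d(2,n)$ is the least diameter of an integral point set with
$n$ points.
\item An integral point set is \emph{almost collinear} if all but one of its
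points lie on a line.
\item $\tau(m)$ is the number of positive divisors of $m$. We put
$T(x)=\max_{m\leq x}\tau(m)$ and $H(t)=\min\{m:\tau(m)\geq t\}$.
\end{enumerate}
\end{definition}

Throughout, $N$ is a large integer and
\[
 L=\frac{\log N}{\log\log N}.
\]
Implied constants are absolute unless indicated otherwise. We often use
Wigert's theorem \cite[Theorem~317]{HW}, in the form
\begin{equation}\label{eq:wigert}
 \log_2T(x)=(1+o(1))\frac{\log x}{\log\log x}.
\end{equation}

The first theorem determines $F(N)$ up to a constant factor.

\begin{theorem}[Order of magnitude]\label{thm:order}
For all large $N$,
\[
 F(N)\asymp\frac{T(N^2)}{\sqrt L}.
\]
\end{theorem}

Thus $F(N)=4^{(1+o(1))L}$. Previously even the base of this exponential was
unknown; the bound of \cite{KW} for collinear points has base $16$. Any finer
estimate for $T$, such as those of Ramanujan \cite{Ramanujan}, now transfers
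to $F$.

The second theorem gives the shape of every set whose size is near the
maximum on this exponential scale.

\begin{theorem}[Structure of large sets]\label{thm:structure}
If $N$ is sufficiently large, then every integral point set with diameter at
most $N$ and at least $3.9^{L}$ points is almost collinear.
\end{theorem}

Kurz and Wassermann verified by computer that the sets attaining $d(2,n)$ are
almost collinear for $9\leq n\leq122$, and conjectured that this holds for all
$n\geq9$ \cite[Theorem~3 and Conjecture~2]{KW}. The two theorems prove their
conjecture for large $n$ and evaluate $d(2,n)$.

\begin{corollary}[Minimum diameter]\label{cor:diameter}
The following hold for all sufficiently large $n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $n$-point integral point set of diameter $d(2,n)$ is almost
collinear.
\item The ratio of $d(2,n)$ to $H(n\sqrt{\log n})^{1/2}$ lies between two
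fixed powers of $\log n$, and
\[
 d(2,n)=n^{(1/\log4+o(1))\log\log n}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Put $N=d(2,n)$; this tends to infinity with $n$. An integral point set with at
least $n$ points contains one with exactly $n$ points, so
$F(N-1)<n\leq F(N)$. Theorem~\ref{thm:order} and Lemma~\ref{lem:T}(ii) below
give $n\asymp T(N^2)/\sqrt L$. Hence $\log_2n=(2+o(1))L$ by
\eqref{eq:wigert}. In particular $n\geq3.9^L$, and (i) follows from
Theorem~\ref{thm:structure}.

The same estimate gives $\log\log N\sim\log\log n$, and therefore the
displayed formula. It also gives $T(N^2)\asymp n\sqrt{\log n}$. By
Lemma~\ref{lem:T}(i), for a sufficiently large constant $A$ we have
\[
 T\bigl(N^2(\log N)^{-A}\bigr)<n\sqrt{\log n}\leq T\bigl(N^2(\log N)^{A}\bigr).
\]
Thus $H(n\sqrt{\log n})$ lies between $N^2(\log N)^{-A}$ and $N^2(\log N)^A$.
Since $\log N\leq(\log n)^2$, this proves (ii).
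\end{proof}

We use the following structure theorem as a black box.

\begin{theorem}[Greenfeld--Iliopoulou--Peluse {\cite[Theorem~1.1]{GIP}}]
\label{thm:GIP}
Let $S\subset[-N,N]^2$ have integral pairwise distances. Then either
$|S|\leq(\log N)^{O(1)}$, or some line or circle contains all but
$O((\log\log N)^2)$ points of $S$.
\end{theorem}

\subsection*{Outline of the argument}

Three further ingredients are needed.

First, the points of a line at integral distance from one outside point
correspond to divisors of a single integer, essentially the decomposition
number of \cite{KW}. This integer may be as large as $N^4$. Whenever it is
much larger than $N^2$, however, the relevant divisors lie in one residue
class to a large modulus. A theorem of Lenstra \cite{Lenstra} then reduces its
effective size to $N^2$, and Erd\H{o}s's antichain argument for the
Littlewood--Offord problem \cite{ErdosLO} supplies the factor $L^{-1/2}$.

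Second, a circle carries at most $3T(N)$ points. As in \cite{BatOchir,GIP},
we factor the points in an imaginary quadratic field. We then regard their
exponent vectors as a code of large minimum distance, an idea that goes back
at least to Cilleruelo and C\'ordoba \cite{CC}, and apply the Singleton bound.

Third, two points off the line define a curve of genus one. If the line
carries nearly $4^L$ points, this curve splits into four lines modulo more
than $L$ primes. We sort the points according to the line on which they reduce
at $0.95L$ of these primes, and show that each class is bounded. The tool is
the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic and
global forms due to Heath-Brown and Salberger \cite{HB,Salberger}. Sorting
integral points by their reduction at bad primes is also a step in the work of
Helfgott and Venkatesh \cite{HV}. What is specific to the present problem is
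the local expansion in Lemma~\ref{lem:local}. It gives enough divisibility to
use fewer than $L$ primes, and hence far fewer than $4^L$ classes.

Section~\ref{sec:divisors} collects the estimates for divisors.
Section~\ref{sec:order} proves Theorem~\ref{thm:order}, and
Section~\ref{sec:two} proves Theorem~\ref{thm:structure}.
Section~\ref{sec:limits} discusses sharpness and what remains open.

\section{The maximal number of divisors, and divisors in short intervals}
\label{sec:divisors}

\subsection{Regularity of $T$}

We write $v_p$ for the $p$-adic valuation.

\begin{lemma}\label{lem:T}
Let $x$ be sufficiently large.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $1\leq y\leq x$, then
$T(x/y)\leq2^{\,1-\log y/(2\log\log x)}\,T(x)$.
\item For each fixed $A>0$, we have $T(x)\ll_AT\bigl(x/(\log x)^A\bigr)$.
\item If $m$ is the least integer with $\tau(m)=T(x)$, then
$p^{v_p(m)}\leq(\log x)^6$ for every prime $p$.
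\end{enumerate}
\end{lemma}

\begin{proof}
An integer $m\leq x$ has at most $\log_2x$ prime factors. By Chebyshev's
estimate, at least $\log x$ primes up to $(\log x)^2$ do not divide it. If
$m\leq x/y$, multiply $m$ by $j=\lfloor\log y/(2\log\log x)\rfloor$ of these
primes. The product is at most $x$ and has $2^j\tau(m)$ divisors. This proves
(i).

Now let $m$ be as in (iii). It has a prime factor exceeding $\sqrt{\log x}$,
for otherwise $\log_2\tau(m)\leq\sqrt{\log x}\,\log_2(1+\log_2x)$, contrary to
\eqref{eq:wigert}. Dividing by this prime at most halves the number of
divisors. Hence $T(x)\leq2T(x/\sqrt{\log x})$, and $O_A(1)$ iterations give
(ii).

For (iii), choose a prime $q\leq(\log x)^2$ not dividing $m$, and put
$a=v_p(m)$. If $a=1$ and $p>q$, then $mq/p$ is smaller than $m$ and has the
same number of divisors. If $a\geq2$ and $p^{\lfloor a/2\rfloor}>q$, then
$mq/p^{\lfloor a/2\rfloor}$ is smaller than $m$ and has more divisors. Both
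are impossible. Since $a\leq3\lfloor a/2\rfloor$ for $a\geq2$, we obtain
$p^a\leq q^3$ in all cases.
\end{proof}

\subsection{Short intervals}

Put $z=\log N/(\log\log N)^3$, and call a prime \emph{large} if it exceeds
$z$. We have $\log z\sim\log\log N$ and $z\log\log N=o(L)$. Therefore,
uniformly for $m\leq N^3$,
\begin{equation}\label{eq:large}
 \log_2\tau(m)=\sum_{p>z}\log_2(1+v_p(m))+o(L),
 \qquad
 \sum_{p>z}v_p(m)\leq\frac{\log m}{\log\log N}+o(L).
\end{equation}
We shall also use the elementary inequality
\begin{equation}\label{eq:fourfifths}
 \log_2(1+a)\leq\tfrac45a\qquad(a\in\Z_{\geq0},\ a\neq1).
\end{equation}

\begin{lemma}\label{lem:upper}
Let $y\geq1$, and let $m$ be a positive integer with $m\leq4N^2/y$. Every
interval $[Y,4y^3Y]$ with $Y>0$ contains $O(T(N^2)/\sqrt L)$ divisors of $m$.
\end{lemma}

\begin{proof}
We may assume that $\tau(m)>T(N^2)/\sqrt L$, so that
$\log_2\tau(m)\geq(2-o(1))L$. Let $p_1,\ldots,p_s$ be the large primes
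dividing $m$ exactly once. By \eqref{eq:large} and \eqref{eq:fourfifths},
\[
 (2-o(1))L\leq s+\tfrac45(2L-s)+o(L),
\]
and hence $s\geq L$.

Write $m=m'p_1\cdots p_s$, and fix a divisor $U'$ of $m'$. The sets
$I\subset\{1,\ldots,s\}$ for which $U'\prod_{i\in I}p_i$ lies in a given
interval $[Y',zY')$ form an antichain. By Sperner's theorem there are at most
$\binom{s}{\lfloor s/2\rfloor}\leq2^s/\sqrt s$ of them. Summing over $U'$
shows that $[Y',zY')$ contains at most $\tau(m)/\sqrt L$ divisors of $m$.

Put $\lambda=\log y/\log\log N$. The interval in the statement is covered by
$O(1+\lambda)$ intervals of the form $[Y',zY')$. Parts (i) and (ii) of
Lemma~\ref{lem:T}, with $x=4N^2$, give $\tau(m)\ll2^{-\lambda/3}T(N^2)$. The
lemma follows because $(1+\lambda)2^{-\lambda/3}$ is bounded.
\end{proof}

\begin{lemma}\label{lem:lower}
There is an absolute constant $A$ with the following property. For every
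large $x$, some integer $m\leq x$ has $\gg T(x)\sqrt{\log\log x/\log x}$
divisors between $\sqrt m\,(\log x)^{-A}$ and $\sqrt m\,(\log x)^{A}$.
\end{lemma}

\begin{proof}
Take $m$ as in Lemma~\ref{lem:T}(iii), let $U$ be a uniformly random divisor
of $m$, and put $b=3\log\log x$. Then $W=\log(U/\sqrt m)$ is the sum of the
independent centered variables
\[
 W_p=\bigl(v_p(U)-\tfrac12v_p(m)\bigr)\log p,
 \qquad |W_p|\leq\tfrac12v_p(m)\log p\leq b.
\]
Its variance $\sigma^2$ is at most $b\log x$. By the Berry--Esseen theorem
\cite[Section~XVI.5]{Feller}, the distribution function of $W/\sigma$ differs
from the standard normal one by at most
$C_0\sigma^{-3}\sum_p\mathbb E|W_p|^3\leq C_0b/\sigma$, where $C_0$ is
absolute.

Put $B=5(C_0+1)$. The normal density exceeds $1/5$ on $[-1,1]$. Thus, if
$\sigma\geq Bb$,
\[
 \mathbb P(|W|\leq Bb)\geq\bigl(\tfrac25B-2C_0\bigr)\frac b\sigma
 =\frac{2b}{\sigma}\geq2\sqrt{\frac b{\log x}}.
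\]
If $\sigma<Bb$, Chebyshev's inequality gives $\mathbb P(|W|\leq2Bb)\geq3/4$.
In either case the lemma holds with $A=6B$.
\end{proof}

\section{Lines, circles, and the order of magnitude}\label{sec:order}

\subsection{The construction}

The lower bound comes from the classical almost collinear configuration
\cite{AE,KW}, with the parameter supplied by Lemma~\ref{lem:lower}.

\begin{proposition}\label{prop:construction}
We have $F(N)\gg T(N^2)/\sqrt L$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:lower} with $x=N^2/(\log N)^{2A+1}$. By
Lemma~\ref{lem:T}(ii), it gives an integer $m$ with $\gg T(N^2)/\sqrt L$
divisors $U$ such that both $U$ and $m/U$ are at most $N/2$. Take the points
\begin{equation}\label{eq:config}
 (0,2\sqrt m)\qquad\text{and}\qquad(U-m/U,\,0)
\end{equation}
for these $U$. The abscissas $U-m/U$ are distinct integers in $[-N/2,N/2]$.
The distance from $(U-m/U,0)$ to $(0,2\sqrt m)$ is the integer
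$U+m/U\leq N$.
\end{proof}

\subsection{One point off a line}\label{sec:one}

Consider an integral point set of diameter at most $N$, and a line containing
at least two of its points. Choose coordinates in which the points on the line
are $(x,0)$ with $x\in X\subset\{0,\ldots,N\}$. Let $P=(\xi,\eta)$ be a point
of the set with $\eta\neq0$, and let $r_x\leq N$ be its distance from $(x,0)$.

For distinct $x,x'\in X$, the number
$2\xi(x-x')=x^2-x'^2-r_x^2+r_{x'}^2$ is an integer. Thus $2\xi$ is rational,
and its denominator $g$ is at most $N$. Define
\[
 u_x=2(r_x+x-\xi),\qquad\bar u_x=2(r_x-x+\xi),\qquad\Delta=4\eta^2.
\]
The bar is only a label. These numbers are positive, and
\begin{equation}\label{eq:conic}
 u_x\bar u_x=\Delta,\qquad u_x+\bar u_x=4r_x,\qquad
 u_x-\bar u_x=4(x-\xi).
\end{equation}
In particular, $u_x$ determines $x$, and
\begin{equation}\label{eq:range}
 \Delta\leq4N^2,\qquad\frac{\Delta}{4N}\leq u_x\leq4N.
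\end{equation}
The numbers $gu_x$ and $g\bar u_x$ are integers, congruent modulo $g$ to
$-2g\xi$ and $2g\xi$, respectively. Hence
\[
 D=g^2\Delta
\]
is a positive integer coprime to $g$. The $gu_x$ are distinct divisors of $D$,
all in one reduced residue class modulo $g$.

Lenstra's theorem \cite{Lenstra} states that if $m^{1/3}<g<m$, then $m$ has at
most $11$ positive divisors in any reduced residue class modulo $g$. The same
conclusion is trivial when $m\leq g$.

\begin{proposition}\label{prop:line}
In this notation,
\[
 |X|\leq\tau(D),\qquad|X|\leq22\,T(4N^2/g),\qquad|X|\ll T(N^2)/\sqrt L.
\]
\end{proposition}

\begin{proof}
The first bound has just been proved. Let $D_0$ be the largest divisor of $D$
not exceeding $g^3$. Since $D_0$ is coprime to $g$, either $D_0<g^3$ or
$D_0=g=1$. So $D_0$ has at most $11$ divisors in any reduced class modulo $g$.
If $D_0=D$, then $|X|\leq11$ and we are done.

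Otherwise choose a prime $p$ dividing $D/D_0$, and write $D=D_0pD_1$. The
choice of $D_0$ gives $D_0p>g^3$, so $D_1<\Delta/g$. For each $x\in X$, fix a
factorization
\[
 gu_x=U_0\,p^e\,U_1,\qquad U_0\mid D_0,\quad e\in\{0,1\},\quad U_1\mid D_1.
\]
The pair $(e,U_1)$ determines $U_0$ modulo $g$, so it arises from at most $11$
elements of $X$. Thus $|X|\leq22\,\tau(D_1)$, which gives the second bound.

Put $y=4N^2g/\Delta$. Then $y\geq g$ and $D_1\leq4N^2/y$. By
\eqref{eq:range}, the numbers $gu_x$ lie in an interval whose endpoints have
ratio $4y/g$. Moreover, $1\leq U_0\leq g^3$. For fixed $e$, the numbers $U_1$
therefore lie in an interval whose endpoints have ratio $4g^2y\leq4y^3$.
Lemma~\ref{lem:upper}, applied to $D_1$, gives the third bound.
\end{proof}

\subsection{Circles}

\begin{proposition}\label{prop:circle}
A concyclic set whose distances are integers not exceeding $N$ has at most
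$3T(N)$ points.
\end{proposition}

\begin{proof}
We may assume that there are $n\geq3$ points. Write them as complex numbers
$R\zeta_j^2$, where $R>0$, $|\zeta_j|=1$ and $\zeta_1=1$. For $j\neq k$, put
$\zeta_j/\zeta_k=e^{i\phi}$. The corresponding distance is
$\ell_{jk}=2R|\sin\phi|$. The angle subtended by this chord at a third point
has cosine $\pm\cos\phi$, so $\cos\phi$ is rational by the law of cosines. It
follows that $R^2\in\Q$. With $\rho=iR$, we have
$i\sin\phi=\pm\ell_{jk}\rho/(2R^2)$. Thus every $\zeta_j$ lies in the
imaginary quadratic field $K=\Q(\rho)$, and
\begin{equation}\label{eq:chord}
 \ell_{jk}=\pm\rho\left(\frac{\zeta_j}{\zeta_k}-\frac{\zeta_k}{\zeta_j}\right).
\end{equation}

Since $\zeta_j$ has norm $1$, it is a unit at every non-split prime, and its
valuations at two conjugate primes are opposite. For each split prime $p$,
choose a prime $\fp$ of $K$ above it, and put
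\[
 e_p(j)=v_\fp(\zeta_j)-\min_kv_\fp(\zeta_k),\qquad t_p=\max_je_p(j).
\]
Define $U_j=\prod_pp^{e_p(j)}$ and $M=\prod_pp^{t_p}$. By \eqref{eq:chord},
\[
 v_p(\ell_{jk})\geq v_\fp(\rho)-|e_p(j)-e_p(k)|,
\]
with equality if $e_p(j)\neq e_p(k)$. When $t_p>0$, apply this to a pair with
$|e_p(j)-e_p(k)|=t_p$. Since $\ell_{jk}$ is an integer, we get
$v_\fp(\rho)\geq t_p$. Consequently $\prod_pp^{\,t_p-|e_p(j)-e_p(k)|}$ divides
$\ell_{jk}$ for all $j\neq k$, and so
\begin{equation}\label{eq:code}
 \prod_pp^{|e_p(j)-e_p(k)|}\geq\frac MN\qquad(j\neq k).
\end{equation}

Suppose first that $M\leq N$. If $U_j=U_k$, then $\zeta_j/\zeta_k$ is a unit
of $K$. The units of $K$ have at most three distinct squares, so
$n\leq3\tau(M)\leq3T(N)$.

Now suppose that $M>N$. Let $M_0$ be the largest divisor of $M$ that is less
than $M/N$, and put $M_1=M/M_0>1$. For a prime $q\mid M_1$ we have
$qM_0\geq M/N$, so $M_1/q\leq N$ and $\tau(M_1)\leq2T(N)$. If
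$\gcd(U_j,M_1)=\gcd(U_k,M_1)$, then $|e_p(j)-e_p(k)|\leq v_p(M_0)$ for every
$p$. The product in \eqref{eq:code} is then at most $M_0<M/N$, which forces
$j=k$. Hence $n\leq\tau(M_1)\leq2T(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The lower bound is Proposition~\ref{prop:construction}. For the upper bound,
translate an integral point set of diameter at most $N$ into $[-N,N]^2$. By
Theorem~\ref{thm:GIP}, all but $(\log N)^{O(1)}$ of its points lie on a line
or a circle. A line misses some point of the set, so it contains
$O(T(N^2)/\sqrt L)$ points by Proposition~\ref{prop:line}. A circle contains
at most $3T(N)$ points by Proposition~\ref{prop:circle}. Finally,
\eqref{eq:wigert} shows that both $3T(N)$ and $(\log N)^{O(1)}$ are
$o(T(N^2)/\sqrt L)$.
\end{proof}

\section{Two points off a line}\label{sec:two}

Keep the notation of Section~\ref{sec:one}, and suppose that the integral
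point set contains a second point $P'=(\xi',\eta')\neq P$ with $\eta'\neq0$.
Let $r'_x$, $g'$, $\Delta'$ and $D'$ be the corresponding quantities, and put
\[
 w_x=2(r'_x+x-\xi'),\qquad\bar w_x=2(r'_x-x+\xi').
\]
The integer points $(x,r_x,r'_x)$ lie on the curve
\[
 r^2=Q(x):=(x-\xi)^2+\eta^2,\qquad r'^2=Q'(x):=(x-\xi')^2+\eta'^2.
\]

Let $\mathcal M$ be the set of monomials
\[
 x^ir^jr'^k,\qquad i\geq0,\quad j,k\in\{0,1\},\quad i+j+k\leq19.
\]
It contains one monomial of degree $0$, three of degree $1$, and four of each
degree from $2$ to $19$. Thus $|\mathcal M|=76$, and the sum of the degrees is
$759$. For a set $Y\subset X$ of size $76$, let $\mathcal D(Y)$ be the
determinant whose rows are the values of these monomials at the points
$(x,r_x,r'_x)$, $x\in Y$. It is an integer, defined up to sign, and
\begin{equation}\label{eq:arch}
 |\mathcal D(Y)|\leq76!\,N^{759}.
\end{equation}

\subsection{The local expansion}

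Call an odd prime $p$ \emph{simple} if $v_p(D)=v_p(D')=1$. Such a prime
divides neither $g$ nor $g'$. Hence $\xi,\xi',u_x,\bar u_x,w_x,\bar w_x$ lie
in $\Z_p$, and $v_p(\Delta)=v_p(\Delta')=1$. For each $x\in X$, exactly one of
$u_x,\bar u_x$ and exactly one of $w_x,\bar w_x$ is divisible by $p$. We call
the four possibilities the \emph{types} at $p$. They correspond to the four
lines into which the curve splits modulo $p$.

\begin{lemma}\label{lem:local}
Let $p$ be simple, and let $Y\subset X$ consist of $76$ elements of the same
type at $p$. Then $p^{812}$ divides $\mathcal D(Y)$.
\end{lemma}

\begin{proof}
We omit the subscript $x$. Replacing $r$ by $-r$ replaces $(u,\bar u)$ by
$(-\bar u,-u)$. This preserves \eqref{eq:conic} and changes $\mathcal D(Y)$ at
most by a sign. The same applies to $r'$. We may therefore assume that $p$
divides $u$ and $w$, while $\bar u$ and $\bar w$ are units, at every point of
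$Y$.

Put $c=4(\xi'-\xi)$ and $t=\bar u+w$. The last identity in \eqref{eq:conic}
and its analogue for $P'$ give $t+c=\bar w+u$. So $t$ and $t+c$ are units, and
\[
 h=\frac p{t(t+c)}\in p\Z_p.
\]
Write $\Delta=p\delta$, $\Delta'=p\delta'$ and $uw=ps$, where
$\delta,\delta',s\in\Z_p$. Then
\begin{equation}\label{eq:ut}
 ut=p(\delta+s),\qquad w(t+c)=p(\delta'+s).
\end{equation}
Multiplying these equations gives
\[
 s=h(\delta+s)(\delta'+s).
\]
There is a power series $\Sigma\in V\Z_p[[V]]$ with
$\Sigma=V(\delta+\Sigma)(\delta'+\Sigma)$; its coefficients are found
recursively and depend only on $\delta$ and $\delta'$. Since $p\mid h$, the
map $a\mapsto h(\delta+a)(\delta'+a)$ is a contraction of $\Z_p$. Both $s$ and
$\Sigma(h)$ are fixed points, so they are equal. Now \eqref{eq:ut} becomes
\[
 u=(t+c)\,h\,\bigl(\delta+\Sigma(h)\bigr),\qquad
 w=t\,h\,\bigl(\delta'+\Sigma(h)\bigr).
\]

We have $\bar u=t-w$ and $\bar w=t+c-u$. By \eqref{eq:conic} and its analogue,
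and because $p$ is odd, each of $x,r,r'$ is a fixed $\Z_p$-linear combination
of $1,t,u,w$. Each therefore has the form $A(h)+tB(h)$ with
$A,B\in\Z_p[[V]]$. It follows that every monomial in $\mathcal M$ has the form
\[
 \sum_{i=0}^{19}t^iA_i(h),\qquad A_i\in\Z_p[[V]],
\]
where the series $A_i$ do not depend on the point of $Y$. Modulo $p^{812}$ we
may truncate these series to polynomials.

The definition of $h$ gives $t^2h=p-cth$. Hence, for $i\geq2$ and $j\geq1$,
\[
 t^ih^j=p\,t^{i-2}h^{j-1}-c\,t^{i-1}h^j.
\]
By induction on $i$, every column of $\mathcal D(Y)$ is thus congruent modulo
$p^{812}$ to a finite $\Z_p$-linear combination of the columns of values of
\begin{equation}\label{eq:list}
 1,\ t,\ \ldots,\ t^{19},\qquad h,\ th,\qquad h^2,\ th^2,\qquad\ldots
\end{equation}
Expand the determinant by multilinearity. A nonzero term uses $76$ distinct
functions from \eqref{eq:list}, and at least $56$ of them are of the form
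$h^j$ or $th^j$ with $j\geq1$. The values of these two functions are divisible
by $p^j$. Every term therefore has valuation at least
$2(1+2+\cdots+28)=812$.
\end{proof}

\subsection{Excluding the second point}

\begin{proposition}\label{prop:two}
Let $N$ be sufficiently large. If a line misses at least two points of an
integral point set of diameter at most $N$, then it contains fewer than
$2^{1.95L}$ points of the set.
\end{proposition}

\begin{proof}
Use the notation above, and suppose that $|X|\geq2^{1.95L}$.

\medskip\noindent\emph{There are many simple primes.}
If $g\geq N^{0.06}$, then Proposition~\ref{prop:line} and \eqref{eq:wigert}
give $|X|\leq2^{(1.94+o(1))L}$, a contradiction. The same holds for $g'$.
Thus
\[
 D,\,D'\leq4N^{2.12}.
\]
The numbers $\xi,\xi',\eta^2,\eta'^2$ are rational, and so is
\[
 \norm{P-P'}^2=(\xi-\xi')^2+\eta^2+\eta'^2-2\eta\eta'.
\]
Hence $\eta\eta'\in\Q$, and $DD'=(4gg'\eta\eta')^2$ is a square. So
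$v_p(D)\equiv v_p(D')\pmod2$ for every $p$.

For nonnegative integers $a\equiv a'\pmod2$ with $(a,a')\neq(1,1)$, we have
\[
 \log_2(1+a)+\log_2(1+a')\leq\tfrac45(a+a').
\]
If neither integer is $1$, this follows from \eqref{eq:fourfifths}. If $a=1$,
then $a'\geq3$, and it follows from $1+\log_2b\leq\frac45b$ for $b\geq4$.

Let $\nu$ be the number of large simple primes. Since $|X|$ is at most
$\tau(D)$ and at most $\tau(D')$, the estimates \eqref{eq:large} give
\[
 3.9L\leq\log_2\tau(D)+\log_2\tau(D')
 \leq2\nu+\tfrac45(4.24L-2\nu)+o(L).
\]
Therefore $\nu\geq(1.27-o(1))L$.

\medskip\noindent\emph{A large class of points.}
Choose $\lceil0.95L\rceil$ large simple primes. Their product $\Pi$ satisfies
\[
 \Pi\geq z^{0.95L}=N^{0.95-o(1)}.
\]
Partition $X$ according to the types at all of these primes. There are at most
$4\cdot2^{1.9L}$ classes. Some class $X_0$ therefore has at least
$\frac14\cdot2^{0.05L}>76$ elements.

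\medskip\noindent\emph{A nonzero determinant.}
If $Q=Q'$, then $P'$ is the reflection of $P$ in the line. In that case
$D=g^2\norm{P-P'}^2$ is a square, and there are no simple primes. Hence $Q$
and $Q'$ are distinct monic irreducible polynomials in $\Q[x]$. The functions
$1,\sqrt Q,\sqrt{Q'},\sqrt Q\sqrt{Q'}$ thus form a basis of a field extension
of $\Q(x)$ of degree $4$.

Suppose that $\mathcal D(Y)=0$ for every $76$-element set $Y\subset X_0$. Then
some nontrivial rational linear combination $f$ of the monomials in
$\mathcal M$ vanishes at $(x,r_x,r'_x)$ for all $x\in X_0$. Its norm
\[
 \prod_{\varepsilon,\varepsilon'\in\{\pm1\}}
 f\bigl(x,\varepsilon\sqrt Q,\varepsilon'\sqrt{Q'}\bigr)
\]
is a nonzero polynomial in $x$. Each factor is $O_{f,Q,Q'}(|x|^{19})$ as
$x\to\infty$, so this polynomial has degree at most $76$. It vanishes on
$X_0$, which is impossible. Hence $\mathcal D(Y)\neq0$ for some
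$Y\subset X_0$.

\medskip\noindent\emph{Conclusion.}
By Lemma~\ref{lem:local}, this determinant is divisible by $\Pi^{812}$.
Together with \eqref{eq:arch}, we obtain
\[
 N^{771.4-o(1)}\leq\Pi^{812}\leq|\mathcal D(Y)|\leq76!\,N^{759}.
\]
This is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $S$ be an integral point set of diameter at most $N$ with
$|S|\geq3.9^L$. By Theorem~\ref{thm:GIP}, some line or circle contains all but
$O((\log\log N)^2)$ points of $S$. Since $2^{1.95}<3.9$, it contains at least
$2^{1.95L}$ of them. It is not a circle, because
Proposition~\ref{prop:circle} allows only $3T(N)=2^{(1+o(1))L}$ concyclic
points. It is therefore a line, and by Proposition~\ref{prop:two} it misses at
most one point of $S$.
\end{proof}

\section{Sharpness and limitations}\label{sec:limits}

\paragraph{The threshold in Theorem~\ref{thm:structure}.}
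The number $3.9$ has not been optimized, but it cannot be replaced by any
number below $3$. Let $m_0$ be the largest product of an initial segment of
the primes with $m_0\leq N\exp(-(\log N)^{2/3})$, and put $m=m_0^2$. The prime
number theorem gives $\tau(m)=3^{(1+o(1))L}$. For a random divisor $U$ of $m$,
the variable $\log(U/m_0)$ has mean zero and variance $O(\log N\log\log N)$.
By Chebyshev's inequality, at least half of the divisors satisfy
$U,m/U\leq N/2$. We may now add the mirror image $(0,-2m_0)$ to the
configuration \eqref{eq:config}. The result is an integral point set with
diameter at most $N$ and $3^{(1+o(1))L}$ points, and it is not almost
collinear.

\paragraph{Small $n$.}
The conjecture of Kurz and Wassermann is stated for every $n\geq9$.
Corollary~\ref{cor:diameter} proves it only beyond a bound that we have not
computed. The finitely many values between $122$ and that bound remain open.

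\paragraph{Higher dimensions.}
The lower bound in Theorem~\ref{thm:order} holds for full-dimensional sets in
every $\R^d$ with $d\geq2$. In \eqref{eq:config}, replace the point off the
line by $d-1$ points at mutual distance $1$ on the sphere of radius $2\sqrt m$
about the origin in the hyperplane orthogonal to the line; compare
\cite{Avdeev}. We prove no matching upper bound for $d\geq3$.
Theorem~\ref{thm:GIP} is planar, and the curves of \cite{Qiu} show that lines
and circles are not the only exceptional curves in higher dimensions.

\paragraph{General position.}
Our results concern the largest integral point sets of a given diameter. They
do not decide Erd\H{o}s's question on sets with no three points on a line and
no four on a circle, nor the Erd\H{o}s--Ulam problem on dense rational
distance sets.

\end{document}
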